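\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}{Question}

\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\hd}{\widehat{\mathrm{d}}}
\newcommand{\APSP}{\textup{APSP}}
\newcommand{\MSSP}{\textup{MSSP}}
\newcommand{\Gap}{\textup{Gap}}
\newcommand{\minget}{\overset{\min}{\gets}}

\title{Tight Combinatorial Bounds for Additive Approximation\\
of All-Pairs and Multiple Source Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
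\maketitle

\begin{abstract}
All distances in an undirected unweighted graph with $n$ vertices and $m$ edges can be approximated with additive error $2$ in $\tO(\min\{n^{7/3}, n^{3/2}m^{1/2}\})$ time [Dor, Halperin and Zwick '96]. Every later polynomial improvement relies on fast matrix multiplication. To our knowledge, no super-quadratic lower bound was known for this or any larger additive error, even for combinatorial algorithms.

Our main result is that, under the combinatorial $5$-Clique hypothesis, the algorithms of Dor, Halperin and Zwick are optimal among combinatorial algorithms at every density. More generally, additive error $2k$ requires $n^{2+1/(2^{k+1}-1)-o(1)}$ time under the combinatorial $(2k+3)$-Clique hypothesis. It follows that $2$ is the smallest stretch achievable combinatorially in almost quadratic time, whatever constant additive term is allowed. For $s \ge \sqrt n$ sources, we show that the combinatorial complexity of additive error $2$ in dense graphs is $n^{5/3}s^{2/3}$, up to subpolynomial factors. The main tool is a layered graph in which several disjoint pairs of edge sets each certify a clique, so that a path must backtrack in all of these pairs to avoid finding one.

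Next, we consider the construction of spanners and emulators. Under the combinatorial Boolean matrix multiplication hypothesis, building a $+2$-spanner with $\tO(n^{3/2})$ edges takes $n^{2-o(1)}$ time already for $m = n^{3/2+\eps}$, which matches the known upper bound. Moreover, no emulator with constant additive error and $O(n^{2-\eps})$ edges can be built combinatorially in almost linear time.
\end{abstract}

\tableofcontents

\section{Introduction}

The complexity of exact distances in undirected unweighted graphs is governed by Boolean matrix multiplication (BMM). Seidel \cite{Sei95} solved All-Pairs Shortest Paths (\APSP) in $n^{\omega+o(1)}$ time. Saha, Xu and Ye \cite{SXY26} recently showed that Multiple Source Shortest Paths (\MSSP) from $s$ sources is equivalent, up to $n^{o(1)}$ factors and under a mild assumption on the cost of BMM, to multiplying an $s \times n$ by an $n \times n$ Boolean matrix. For \emph{combinatorial} algorithms, which do not use fast matrix multiplication, the connection is bad news. Unless BMM has a truly subcubic combinatorial algorithm, dense graphs need $sn^{2-o(1)}$ time, and one may as well run breadth-first search (BFS) from every source.

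A small additive error removes this obstacle. Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99} approximated all distances with additive error $2$ in $\tO(n^{5/2})$ time. Dor, Halperin and Zwick \cite{DHZ00} improved this in 1996 to $\tO(\min\{n^{7/3}, n^{3/2}m^{1/2}\})$, and obtained $\tO(n^{2+1/(3k-1)})$ time for error $2k$ with $k \ge 2$. Both works are combinatorial. The exponent $7/3$ stood until Deng et al.\ \cite{DKRVZ22} lowered it with fast matrix multiplication, and further improvements followed by the same means \cite{Dur23,SY24,JKSV26}.

On the side of lower bounds, distinguishing distance $2$ from distance $4$ is as hard as BMM \cite{DHZ00}. This covers additive error $1$ and says nothing about error $2$. As far as we know, it has remained possible that a combinatorial algorithm achieves error $2$ in $\tO(n^2)$ time.

\begin{question}\label{q:main}
How much time does a constant additive error save, for all distances or for some of them?
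\end{question}

\begin{definition}[Additive approximation]
In $+c$-\MSSP{} we are given an undirected unweighted graph $G=(V,E)$ and sources $S \subseteq V$. We must output values with $\dist(u,v) \le \hd(u,v) \le \dist(u,v)+c$ for all $u \in S$ and $v \in V$. The case $S=V$ is $+c$-\APSP. For constants $\sigma,\mu \in (0,1]$, an instance has \emph{type} $(\sigma,\mu)$ if it has $n$ vertices, at most $n^\sigma$ sources and at most $n^{1+\mu}$ edges.
\end{definition}

Our lower bounds use a standard hypothesis (see e.g.\ \cite{ABV18,LVW18,DJVW22}).

\begin{hypothesis}[Combinatorial $h$-Clique]
There is no $\eps>0$ for which a combinatorial algorithm, possibly randomized, detects an $h$-clique in an $N$-vertex graph in $O(N^{h-\eps})$ time.
\end{hypothesis}

For $h=3$ this is equivalent to the combinatorial BMM hypothesis \cite{VW18}. As usual, the word ``combinatorial'' is informal. Our reductions are valid for arbitrary algorithms, and they do no more than enumerate tuples, call the given algorithm, and run Dijkstra's algorithm. We say that a problem requires $n^{T-o(1)}$ time if it has no $O(n^{T-\delta})$ time algorithm for any $\delta>0$.

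\subsection{All-Pairs Shortest Paths}

Our first result shows that both running times of Dor, Halperin and Zwick are optimal.

\begin{theorem}\label{thm:apsp}
Under the combinatorial $5$-Clique hypothesis, for every $\mu \in (0,1]$, combinatorial $+2$-\APSP{} on graphs with at most $m=n^{1+\mu}$ edges requires $\min\{n^{7/3},\, n^{3/2}m^{1/2}\}\cdot n^{-o(1)}$ time.
\end{theorem}

Thus, under the hypothesis, the use of matrix multiplication in \cite{DKRVZ22,Dur23,SY24,JKSV26} is necessary. Theorem~\ref{thm:apsp} is the first level of a hierarchy that covers every constant error and every number of sources. Let $\Gap_r$ be the problem of reporting, for each $(u,v) \in S \times V$, whether $\dist(u,v) \le 2r$ or $\dist(u,v) \ge 4r$. Either answer is allowed for distances in between. An algorithm for $+(2k+1)$-\MSSP, and hence one for $+2k$-\MSSP, solves $\Gap_{k+1}$.

\begin{theorem}\label{thm:main}
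Let $k \ge 1$ and $\sigma,\mu \in (0,1]$, and define
\[
\alpha = \min\left\{ \frac{\mu}{2^k}-\frac{1-\sigma}{2},\ \ \frac{1-2^k(1-\sigma)}{2^{k+1}-1} \right\}.
\]
Under the combinatorial $(2k+3)$-Clique hypothesis, any combinatorial algorithm for $\Gap_{k+1}$ on instances of type $(\sigma,\mu)$ requires
\begin{enumerate}
\item[(a)] $n^{2+\alpha-o(1)}$ time, if $\alpha>0$;
\item[(b)] $n^{1+\sigma+\mu-o(1)}$ time, if $\mu \le 1/(k+1)$ and $\sigma \le 1-k\mu$.
\end{enumerate}
In particular, combinatorial $+2k$-\APSP{} requires $n^{2+1/(2^{k+1}-1)-o(1)}$ time.
\end{theorem}

Since the two distances in $\Gap_r$ differ by a factor of $2$, the theorem also settles which stretch is possible in almost quadratic time. A $(\lambda,c)$-approximation satisfies $\dist(u,v) \le \hd(u,v) \le \lambda\cdot\dist(u,v)+c$. A $(2,1)$-approximation of all distances can be computed combinatorially in $\tO(n^2)$ time \cite{BK07,BK10}.

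\begin{corollary}\label{cor:stretch}
Assume the combinatorial $h$-Clique hypothesis for all $h$. For all constants $\lambda<2$ and $c$, there is $\eps>0$ such that no combinatorial algorithm computes a $(\lambda,c)$-approximation of all distances in $O(n^{2+\eps})$ time.
\end{corollary}

The reduction from BMM gives this conclusion only when $2\lambda+c<4$.

Our reduction is monotone, so it also yields a bound that needs no hypothesis.

\begin{corollary}\label{cor:monotone}
Fix $r \ge 2$. Suppose a monotone circuit receives the adjacency bits of an $n$-vertex graph and has one output per vertex pair, equal to $1$ if the distance is at most $2r$ and to $0$ if it is at least $4r$. Then the circuit has $\Omega(n^{2+1/(2^r-1)}/\log^{2r+1} n)$ gates.
\end{corollary}

\subsection{Multiple Source Shortest Paths}

For error $2$, the bounds of Theorem~\ref{thm:main} remain tight with fewer sources. The matching algorithm is an adaptation of the one in \cite{DHZ00}.

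\begin{theorem}\label{thm:alg}
A deterministic combinatorial algorithm solves $+2$-\MSSP{} with $s$ sources in time
\[
\tO\left(\min\left\{ n\sqrt{sm},\ \ n^2+n^{5/3}s^{2/3} \right\}\right).
\]
\end{theorem}

\begin{corollary}\label{cor:tight}
Let $s=n^\sigma$ and $m=n^{1+\mu}$ with $\sigma,\mu\in(0,1]$, and suppose that $\sigma>1/2$ or $\mu \le 1/2$. Under the combinatorial $5$-Clique hypothesis, the combinatorial complexity of $+2$-\MSSP{} is, up to $n^{o(1)}$ factors,
\[
\min\left\{ sm,\ \ n\sqrt{sm},\ \ n^{5/3}s^{2/3} \right\}.
\]
\end{corollary}

In dense graphs, then, up to $\sqrt n$ sources cost $\tO(n^2)$ time, and polynomially more sources cost polynomially more. If $m \le n^{3/2}$ and $sm \le n^2$, an error of $2$ gives no polynomial saving over BFS from every source.

\subsection{Constructing Spanners and Emulators}

A weighted graph $F$ on the vertex set of $G$ is a $+c$-\emph{emulator} if $\dist_G \le \dist_F \le \dist_G+c$ for all pairs. It is a $+c$-\emph{spanner} if it is also a subgraph of $G$. There are $\tO(n^2)$ time constructions of $+2$-spanners with $\tO(n^{3/2})$ edges \cite{DHZ00} and of $+6$-spanners with $\tO(n^{4/3})$ edges \cite{Woo10}. One application in \cite{SXY26} is a faster algebraic construction of $+4$-emulators. None of these running times is almost linear in $m$ when $m$ is polynomially smaller than $n^2$. We show that this is unavoidable for combinatorial algorithms, and here the BMM hypothesis suffices.

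\begin{theorem}\label{thm:spanner}
Let $k \ge 1$, $\mu \in [1/(k+1),1)$ and $\delta>0$. Under the combinatorial BMM hypothesis, each of the following tasks requires $n^{1+\mu+(1-\mu)/k-o(1)}$ time for combinatorial algorithms on graphs with at most $n^{1+\mu}$ edges:
\begin{enumerate}
\item[(a)] constructing a $+(2k+1)$-spanner with $O(n^{1+\mu-\delta})$ edges;
\item[(b)] constructing a $+(2k+1)$-emulator with $O(n^{2\mu-\delta})$ edges.
\end{enumerate}
\end{theorem}

\paragraph{Additive error 2.}
For $k=1$ the bound is $n^{2-o(1)}$, whatever $\mu$ is. So the quadratic construction of $+2$-spanners in \cite{DHZ00} is optimal at every density $m=n^{3/2+\eps}$. It is also optimal for $+2$-emulators with $\tO(n^{3/2})$ edges when $m=n^{7/4+\eps}$.

\paragraph{Any constant error.}
Given constants $c$ and $\eps>0$, take $k \ge c/2$ and $\mu<1$ close enough to $1$ that $2\mu>2-\eps$. Part (b) then rules out a combinatorial $m^{1+o(1)}$ time construction of $+c$-emulators with $O(n^{2-\eps})$ edges.

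\subsection{Related Works}

\begin{enumerate}
\item Layered graphs of tuples. Such graphs have been used to prove hardness of approximating the diameter \cite{BRSVW18}, and to reduce clique detection to approximating $n$ given distances \cite{DJVW22}. We take this format from those works. Our new step is to guess discarded coordinates a second time, so that the same clique is certified in several places.

\item Size lower bounds. Abboud and Bodwin \cite{AB17} amplify additive error by making a path cross many copies of an obstacle, and we share that general aim. The fraction $1/(2^{k+1}-1)$ also appears in the size of the emulators of Thorup and Zwick \cite{TZ06} and in the lower bounds of Abboud, Bodwin and Pettie \cite{ABP18}. Those results concern space, and our proofs do not use them.

\item Algebraic algorithms. Our bounds do not apply to algorithms that use fast matrix multiplication. With $\omega \le 9/4$ \cite{OAI26}, even exact \APSP{} is faster than $n^{7/3}$. With the bound $\omega(1,1/2,1)=2$ of Uzna\'nski \cite{Uzn26}, the algorithm of \cite{SXY26} handles $\sqrt n$ sources exactly in $n^{2+o(1)}$ time. The refutation of the weighted APSP, 3SUM and Zero-Weight Clique hypotheses \cite{AV26} is algebraic as well, and does not affect the hypotheses used here.
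\end{enumerate}

\subsection{Open Questions}

Our answer to Question~\ref{q:main} is incomplete in three ways.

\begin{enumerate}
\item For $k \ge 2$ we do not have matching bounds. For $+4$-\APSP{} our exponent is $15/7$, while \cite{DHZ00} achieves $11/5$. Which is correct?
\item We prove nothing against algebraic algorithms. Can they solve $+2$-\APSP{} in $n^{2+o(1)}$ time?
\item Corollary~\ref{cor:tight} leaves out the range $s \le \sqrt n$, $m>n^{3/2}$. What is the complexity there when $s$ is polynomially below $\sqrt n$ and $m$ is polynomially below $n^2$?
\end{enumerate}

\paragraph{Outline.}
Section~\ref{sec:overview} explains the ideas and Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:lb} proves the lower bounds for distances. Section~\ref{sec:alg} gives the matching algorithm. Section~\ref{sec:spanner} treats spanners and emulators.

\section{Technical Overview}\label{sec:overview}

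\subsection{Warm-Up: Additive Error 2}

The reduction from BMM uses three layers, with one matrix encoded between each two. A zero entry of the product only forces the distance up from $2$ to $4$, because a path may step backward once. A single backward step bypasses the constraints stored between two layers, and an algorithm with error $2$ is free to use it. We therefore need a graph that still certifies a solution after one such step, wherever it occurs.

Suppose we look for a clique with one vertex in each of five parts. The parts $Z,X_1,Y_1$ have size $n^{1/3}$, and $X_2,Y_2$ have size $n^{2/3}$. Brute force takes $n^{7/3}$ time. We build five layers, each consisting of the $n$ tuples in a product of parts:
\[
X_1\times X_2 \ \ \text{---}\ \ Z\times X_2 \ \ \text{---}\ \ Z\times X_1\times Y_1 \ \ \text{---}\ \ Z\times Y_2 \ \ \text{---}\ \ Y_1\times Y_2 .
\]
Tuples in consecutive layers are adjacent if they agree on their common parts and together form a clique. We read off the distance from $(x_1,x_2)$ to $(y_1,y_2)$ whenever these four vertices form a clique. If some $z$ completes them to a $5$-clique, the distance is $4$.

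Now consider any path of length less than $8$ between such a pair. It steps backward at most once, so one of two cases applies.
\begin{itemize}
\item It crosses each of the two \emph{outer} edge sets exactly once. In between it stays in the three middle layers, where the $Z$-coordinate never changes. The first and last edges then show that this $z$ completes $x_1,x_2,y_1,y_2$ to a clique.
\item It crosses each of the two \emph{inner} edge sets exactly once, through one middle vertex $(z,x_1',y_1')$. The outer edges never change $x_2$ or $y_2$. So $z,x_1',y_1',x_2,y_2$ is a clique, although $x_1',y_1'$ may differ from $x_1,y_1$.
\end{itemize}
In both cases a $5$-clique exists. An algorithm with error $2$ therefore detects the clique.

\subsection{Larger Errors}

To withstand $k$ backward steps we nest $k+1$ pairs of edge sets. The $j$-th pair discards $X_j$ on the left and $Y_j$ on the right. The next pair can no longer trust these coordinates, so it guesses both of them afresh. To make room for the two guesses, it must discard a part as large as $X_j$ and $Y_j$ together. Hence the exponents of the part sizes double: $\alpha,2\alpha,\dots,2^k\alpha$. They sum to $1$, which gives $\alpha=1/(2^{k+1}-1)$.

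\subsection{Spanners and Emulators}

For spanners we place $k+1$ copies of a triangle instance in series. We write each vertex of one part as a tuple of $k+1$ digits. Copy $j$ forgets digit $j$ and remembers the others. To close a triangle in copy $j$, a path must recover the forgotten digit. It has no choice about this, because all other copies preserve digit $j$ and the two ends of the path agree on it. So a spanner with small error must keep an edge that lies in a triangle. If the spanner is sparse, we can afford to test all of its edges.

\section{Preliminaries}\label{sec:prelims}

Let $[t]=\{1,\dots,t\}$. The notation $\tO$ hides polylogarithmic factors, and $x \minget y$ means $x \gets \min(x,y)$. All input graphs are undirected and unweighted. The parameters $k,r,t,\sigma,\mu$ are constants. A randomized algorithm must produce an entirely correct output with probability at least $2/3$. Our reductions repeat each subproblem $O(\log N)$ times and take the majority answer.

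A \emph{layered graph} has a sequence of vertex layers, and all its edges join consecutive layers. We call the set of edges between two consecutive layers a \emph{link}. A path \emph{crosses} a link each time it uses one of its edges.

\begin{lemma}\label{lem:clean}
Suppose a layered graph has $\ell$ links, partitioned into $t$ groups. Let $\pi$ be a path of length less than $\ell+2t$ from the first layer to the last. Then there is a group all of whose links are crossed exactly once by $\pi$. For each link in this group, $\pi$ stays on the first layer's side of the link before the crossing, and on the last layer's side after it.
\end{lemma}

\begin{proof}
Each link is a cut that separates the ends of $\pi$, so it is crossed an odd number of times. If every group had a link crossed at least three times, $\pi$ would have length at least $\ell+2t$. The last statement holds because $\pi$ changes sides only when it crosses the link.
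\end{proof}

We will split clique instances into unbalanced pieces in the usual way.

\begin{lemma}\label{lem:split}
Let $e_1,\dots,e_h \in [0,1]$ and $T=\sum_i e_i$. Detecting an $h$-clique in an $N$-vertex graph reduces to $O(N^{h-T})$ instances of detecting an $h$-clique in an $h$-partite graph whose $i$-th part has at most $N^{e_i}$ vertices.
\end{lemma}

\begin{proof}
Make $h$ copies of the vertex set, and join two vertices in different copies if their originals are adjacent. This graph has an $h$-clique if and only if the input does. Split the $i$-th copy into $O(N^{1-e_i})$ groups of size at most $N^{e_i}$, and form one instance for each choice of one group per copy.
\end{proof}

The instances need not be written down, since adjacency can be looked up in the input.

\section{Lower Bounds for Approximate Distances}\label{sec:lb}

\subsection{The Graph}

Fix $r \ge 2$. Let $H$ be a $(2r+1)$-partite graph with parts $Z,X_1,\dots,X_r,Y_1,\dots,Y_r$. A \emph{bag} is a set of parts, and a \emph{tuple} on a bag chooses one vertex from each part in the bag. For $j\in[r]$ define the bags
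\[
W_j=\{Z\}\cup\{X_i,Y_i : i<j\},\qquad
A_j=W_j\cup\{X_i : i>j\},\qquad
B_j=W_j\cup\{Y_i : i>j\}.
\]
Also let $A_0=\{X_1,\dots,X_r\}$ and $B_0=\{Y_1,\dots,Y_r\}$. Note that $A_r=B_r=W_r$. The definitions give, for every $j\in[r]$,
\begin{equation}\label{eq:union}
A_{j-1}\cup A_j=W_j\cup\{X_i : i\ge j\},\qquad
B_{j-1}\cup B_j=W_j\cup\{Y_i : i\ge j\}.
\end{equation}

\begin{mdframed}
{\bf The graph $G(H)$.}
\begin{enumerate}
\item There are $2r+1$ layers, in the order $L_0,L_1,\dots,L_r=R_r,\dots,R_1,R_0$. Layer $L_j$ has one vertex for each tuple on $A_j$, and layer $R_j$ has one for each tuple on $B_j$.
\item Let $I$ and $I'$ be the bags of two consecutive layers. For each tuple on $I\cup I'$ that is a clique of $H$, add an edge between its restriction to $I$ and its restriction to $I'$.
\item Call $(u,v)\in L_0\times R_0$ a \emph{test pair} if the $2r$ vertices of $H$ in $u$ and $v$ form a clique.
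\end{enumerate}
\end{mdframed}

By construction, the two ends of an edge agree on every part that their bags share.

\begin{lemma}\label{lem:gap}
If $H$ has a $(2r+1)$-clique, then some test pair is at distance $2r$ in $G(H)$. Otherwise, every test pair is at distance at least $4r$.
\end{lemma}

\begin{proof}
Suppose $H$ has a $(2r+1)$-clique. Its restrictions to $A_0,\dots,A_r=B_r,\dots,B_0$ form a path of length $2r$, and the ends of this path are a test pair.

Conversely, let $\pi$ be a path of length less than $4r$ between a test pair $u=(x_1,\dots,x_r)$ and $v=(y_1,\dots,y_r)$. We find a $(2r+1)$-clique. For $j\in[r]$, let group $j$ consist of the link between $L_{j-1}$ and $L_j$ and the link between $R_j$ and $R_{j-1}$. By Lemma~\ref{lem:clean} with $\ell=2r$ and $t=r$, there is a $j$ for which $\pi$ crosses both links of group $j$ exactly once. Let $e$ and $e'$ be the two crossing edges, in this order. They split $\pi$ into three subpaths.
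\begin{enumerate}
\item The subpath before $e$ stays in $L_0,\dots,L_{j-1}$. All these bags contain $X_j,\dots,X_r$. So every vertex of the subpath has coordinates $x_j,\dots,x_r$ in these parts.
\item The subpath between $e$ and $e'$ stays in $L_j,\dots,L_r=R_r,\dots,R_j$. All these bags contain $W_j$. So every vertex of the subpath has the same restriction $w$ to $W_j$.
\item The subpath after $e'$ stays in $R_{j-1},\dots,R_0$. So every vertex of it has coordinates $y_j,\dots,y_r$ in the parts $Y_j,\dots,Y_r$.
\end{enumerate}
By \eqref{eq:union}, the edge $e$ shows that $w\cup\{x_j,\dots,x_r\}$ is a clique, and the edge $e'$ shows that $w\cup\{y_j,\dots,y_r\}$ is a clique. Since $(u,v)$ is a test pair, $\{x_j,\dots,x_r,y_j,\dots,y_r\}$ is a clique. Every two vertices of
\[
w\cup\{x_j,\dots,x_r\}\cup\{y_j,\dots,y_r\}
\]
lie together in one of these three cliques. This set has one vertex in each of the $2r+1$ parts, so it is a $(2r+1)$-clique.
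\end{proof}

The graph $G(H)$ may be disconnected. If desired, add a new vertex and join it to every other vertex by a path of length $2r$. This changes the size by a constant factor and preserves Lemma~\ref{lem:gap}.

\subsection{Choosing the Part Sizes}

Give each part $P$ an exponent $e(P)\in[0,1]$. For a bag $I$, write $e(I)=\sum_{P\in I}e(P)$, and let $T$ be the sum of all $2r+1$ exponents. We call $e$ \emph{admissible} for $(\sigma,\mu)$ if:
\begin{enumerate}
\item (Vertices) $e(I)\le 1$ for the bag $I$ of every layer.
\item (Edges) $e(I\cup I')\le 1+\mu$ for the bags $I,I'$ of every two consecutive layers.
\item (Sources) $e(A_0)\le\sigma$.
\end{enumerate}

\begin{lemma}\label{lem:reduction}
Let $e$ be admissible for $(\sigma,\mu)$, with $T>1+\max(\sigma,\mu)$. If $\Gap_r$ on instances of type $(\sigma,\mu)$ can be solved in $O(n^{T-\delta})$ time for some $\delta>0$, then $(2r+1)$-cliques can be detected in $O(N^{2r+1-\eps})$ time for some $\eps>0$.
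\end{lemma}

\begin{proof}
Lemma~\ref{lem:split} produces $O(N^{2r+1-T})$ instances $H$ in which each part $P$ has at most $N^{e(P)}$ vertices. For each instance, build $G(H)$ by enumerating the tuples on each union of consecutive bags. This takes $O(N^{1+\mu})$ time. Add isolated vertices until there are $n=(2r+1)N$ vertices, and let $S=L_0$. There are at most $2rN^{1+\mu}\le n^{1+\mu}$ edges and at most $N^\sigma\le n^\sigma$ sources, so the instance has type $(\sigma,\mu)$.

Solve $\Gap_r$, and accept if the answer is ``at most $2r$'' for some test pair. This is correct by Lemma~\ref{lem:gap}. Listing the test pairs takes $O(N^{1+\sigma})$ time. The total time is
\[
\tO\left(N^{2r+1-T}\left(N^{T-\delta}+N^{1+\max(\sigma,\mu)}\right)\right),
\]
which is $O(N^{2r+1-\eps})$ for every $\eps<\min\{\delta,\,T-1-\max(\sigma,\mu)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
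Let $r=k+1$, so that $2r+1=2k+3$. By Lemma~\ref{lem:reduction}, it suffices to give admissible exponents with the right sum. We use two identities that follow from \eqref{eq:union}:
\begin{equation}\label{eq:step}
A_0\cup A_1=A_0\cup\{Z\},\qquad
A_{j-1}\cup A_j=A_{j-1}\cup\{X_{j-1},Y_{j-1}\}\quad(2\le j\le r).
\end{equation}
The same identities hold with $B$ in place of $A$.

\paragraph{Part (a).}
Let $\beta=\alpha+1-\sigma$ and $\gamma=\alpha+\beta=2\alpha+1-\sigma$. The two upper bounds on $\alpha$ in its definition are equivalent to
\begin{equation}\label{eq:constraints}
2^{k-1}\gamma\le\mu \qquad\text{and}\qquad \beta+(2^k-1)\gamma\le 1 .
\end{equation}
Set
\begin{align*}
e(X_1)&=\alpha,\qquad e(Y_1)=e(Z)=\beta,\\
e(X_j)=e(Y_j)&=2^{j-2}\gamma \qquad (2\le j\le k),\\
e(X_r)=e(Y_r)&=1-\beta-(2^{k-1}-1)\gamma .
\end{align*}
These numbers lie in $[0,1]$ by \eqref{eq:constraints}. We have $e(B_0)=1$ and $e(A_0)=1-\beta+\alpha=\sigma$. Hence the source condition holds, and $T=\sigma+1+\beta=2+\alpha>1+\max(\sigma,\mu)$.

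For $j\in[k]$ we have $e(X_j)+e(Y_j)=2^{j-1}\gamma$. Therefore
\[
e(W_j)=\beta+(2^{j-1}-1)\gamma \qquad (j\in[r]).
\]
For $j\in[k]$ this equals $\sum_{i\le j}e(Y_i)$, and so $e(B_j)=e(B_0)=1$. Also $e(A_j)=e(B_j)$, because $e(X_i)=e(Y_i)$ for $i\ge 2$. For the middle layer, $e(W_r)=\beta+(2^k-1)\gamma\le 1$ by \eqref{eq:constraints}. This proves the vertex condition.

By \eqref{eq:step}, the union of two consecutive bags has exponent at most $1+\beta$ for $j=1$, and at most $1+2^{j-2}\gamma$ for $2\le j\le r$. Both are at most $1+2^{k-1}\gamma\le 1+\mu$. This proves the edge condition.

\paragraph{Part (b).}
Set $e(Z)=\mu$, set $e(X_j)=0$ and $e(Y_j)=\mu$ for $j\in[k]$, and set $e(X_r)=\sigma$ and $e(Y_r)=1-k\mu$. Then $e(A_0)=\sigma$, $e(B_0)=1$ and $T=1+\sigma+\mu>1+\max(\sigma,\mu)$.

We have $e(W_j)=j\mu$. For $j\in[k]$ this gives $e(A_j)=j\mu+\sigma\le 1$ and $e(B_j)=1$. For the middle layer, $e(W_r)=(k+1)\mu\le 1$. By \eqref{eq:step}, each union of consecutive bags has exponent at most $1+\mu$. So $e$ is admissible.

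\medskip
Finally, $\sigma=\mu=1$ gives $\alpha=1/(2^{k+1}-1)$, which is the statement for \APSP.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:apsp}]
Apply Theorem~\ref{thm:main}(a) with $k=1$ and $\sigma=1$. Then $\alpha=\min\{\mu/2,1/3\}>0$, and $n^{2+\mu/2}=n^{3/2}m^{1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stretch}]
Choose an integer $r\ge 2$ with $r>c/(4-2\lambda)$. Then $2r\lambda+c<4r$, so a $(\lambda,c)$-approximation solves $\Gap_r$. By Theorem~\ref{thm:main}, any positive $\eps<1/(2^r-1)$ works.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Alon and Boppana \cite{AB87} proved that, for fixed $h\ge3$, a monotone circuit detecting $h$-cliques in $N$-vertex graphs has $\Omega(N^h/\log^h N)$ gates. Let the given circuit have $M$ gates, and let $N=\lfloor n/(2r+1)\rfloor$. Use the reduction of Lemma~\ref{lem:reduction} with the exponents from Theorem~\ref{thm:main}(a) for $\sigma=\mu=1$, padding each graph to $n$ vertices. Here $T=2+1/(2^r-1)$.

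Each adjacency bit of $G(H)$, and the bit saying whether a given pair is a test pair, is either the constant $0$ or an AND of $O(1)$ input bits. The reduction outputs the OR, over all instances and all $(u,v)\in L_0\times R_0$, of the AND of the test bit and the circuit's output for $(u,v)$. We obtain a monotone circuit for $(2r+1)$-cliques with $O(N^{2r+1-T}(M+N^2))$ gates. Hence $M+N^2=\Omega(N^T/\log^{2r+1}N)$, and the claim follows because $T>2$.
\end{proof}

\section{A Matching Algorithm for Multiple Sources}\label{sec:alg}

We prove Theorem~\ref{thm:alg}. We may treat each connected component separately, so assume that $G$ is connected. For $d\ge1$, let $E_d$ be the set of edges that have an endpoint of degree less than $d$. Then $|E_d|\le\min(m,nd)$. We use the standard greedy hitting set.

\begin{lemma}[\cite{ACIM99,DHZ00}]
For $1\le d\le n$, one can compute in $\tO(m+n)$ deterministic time a set $H_d$ of $O((n/d)\log n)$ vertices such that every vertex of degree at least $d$ has a neighbor in $H_d$.
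\end{lemma}

For each vertex of degree at least $d$, fix one edge to $H_d$. Let $F_d$ be the set of these edges. Steps 3 and 4 below follow \cite{DHZ00}. Step 2 treats high degrees one scale at a time, as in \cite{DKRVZ22,SY24}.

\begin{mdframed}
{\bf Input:} Graph $G$, sources $S$, and thresholds $1\le d_1\le d_2\le n$.
\begin{enumerate}
\item Set $\hd(u,v)\gets\infty$ for all $u\in S$ and $v\in V$.
\item For each $d\in\{d_2,2d_2,4d_2,\dots\}$ with $d<n$, and each $h\in H_d$:
\begin{enumerate}
\item Run BFS from $h$ in $(V,E_{2d}\cup F_d)$, obtaining distances $D_d(h,\cdot)$.
\item For all $u\in S$ and $v\in V$, update $\hd(u,v)\minget D_d(h,u)+D_d(h,v)$.
\end{enumerate}
\item For each $h\in H_{d_1}$, run BFS from $h$ in $(V,E_{d_2}\cup F_{d_1})$, obtaining distances $D(h,\cdot)$.
\item For each $u\in S$, take the graph $(V,E_{d_1}\cup F_{d_1})$ and add an edge $uh$ of weight $D(h,u)$ for every $h\in H_{d_1}$. Run Dijkstra's algorithm from $u$, and lower each $\hd(u,v)$ to the distance found if it is smaller.
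\end{enumerate}
{\bf Output:} $\hd(u,v)$ for all $u\in S$ and $v\in V$.
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We first check the estimates and then choose the thresholds.

\paragraph{Correctness.}
Every finite estimate is the length of a walk in $G$, so $\hd\ge\dist$. Let $\pi$ be a shortest path from $u\in S$ to $v$, and let $\Delta$ be the largest degree on $\pi$.

{\bf Case 1: $\Delta\ge d_2$.}
Some iteration of Step 2 has $d\le\Delta<2d$, and then $\pi\subseteq E_{2d}$. A vertex of degree $\Delta$ on $\pi$ is joined by $F_d$ to some $h\in H_d$. So $D_d(h,u)+D_d(h,v)\le|\pi|+2$.

{\bf Case 2: $d_1\le\Delta<d_2$.}
Here $\pi\subseteq E_{d_2}$. Let $w$ be the last vertex of $\pi$ with degree at least $d_1$, and let $wh\in F_{d_1}$ with $h\in H_{d_1}$. Then $D(h,u)\le\dist(u,w)+1$, and the part of $\pi$ after $w$ lies in $E_{d_1}$. The graph in Step 4 thus contains a walk from $u$ through $h$ and $w$ to $v$ of length at most $|\pi|+2$.

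{\bf Case 3: $\Delta<d_1$.}
Then $\pi\subseteq E_{d_1}$, and Step 4 finds the exact distance.

\paragraph{Running Time.}
The hitting sets and subgraphs take $\tO(m)$ time to build. For each $d$, Step 2 spends $\tO((n/d)\cdot nd)$ time on BFS and $\tO(sn^2/d)$ time on updates. So Step 2 takes $\tO(n^2+sn^2/d_2)$ time, and it is skipped if $d_2=n$. Step 3 takes $\tO((n/d_1)\min(m,nd_2))$ time, and Step 4 takes $\tO(snd_1)$ time.

With $d_2=n$ and $d_1=\lceil\sqrt{m/s}\,\rceil$, the total is $\tO(n\sqrt{sm})$.

For the second bound, add sources if necessary so that $s\ge\sqrt n$. Set $d_1=(n^2/s)^{1/3}$ and $d_2=(sn)^{1/3}$, so that $d_1\le\sqrt n\le d_2$. Each of $sn^2/d_2$, $n^2d_2/d_1$ and $snd_1$ equals $n^{5/3}s^{2/3}$. This quantity is $n^2$ at $s=\sqrt n$, so the total is $\tO(n^2+n^{5/3}s^{2/3})$ for the original value of $s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
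The exponent in the corollary is
\[
\tau=\min\left\{1+\sigma+\mu,\ \ \frac{3+\sigma+\mu}{2},\ \ \frac{5+2\sigma}{3}\right\}.
\]

Suppose $\sigma+\mu\le1$. The assumption of the corollary then gives $\mu\le1/2$. Hence $\sigma+3\mu\le2$, and $\tau=1+\sigma+\mu$. BFS from every source achieves this exponent, and Theorem~\ref{thm:main}(b) with $k=1$ gives the lower bound.

Suppose $\sigma+\mu>1$. The assumption then gives $\sigma>1/2$. For $k=1$ we have $\alpha=\min\{(\sigma+\mu-1)/2,\,(2\sigma-1)/3\}>0$ and $\tau=2+\alpha$. Theorem~\ref{thm:alg} achieves this exponent, and Theorem~\ref{thm:main}(a) gives the lower bound.
\end{proof}

\section{Lower Bounds for Constructing Spanners and Emulators}\label{sec:spanner}

Let $t=k+1$. Let $H$ be a tripartite graph with parts $P,Q,R$, where $P$ is identified with $[q]^t$ for an integer $q$. For $p\in P$, let $p_{-j}\in[q]^{t-1}$ be $p$ with its $j$-th digit removed.

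\begin{mdframed}
{\bf The graph $G'(H)$.}
\begin{enumerate}
\item There are $3t+1$ layers, in the order $P_0,Q_1,R_1,P_1,\dots,Q_t,R_t,P_t$. Each $P_j$ is a copy of $P$, and $p^{(j)}$ denotes the copy of $p$ in $P_j$. Each $Q_j$ is a copy of $[q]^{t-1}\times Q$, and each $R_j$ is a copy of $[q]^{t-1}\times R$.
\item For $j\in[t]$, \emph{stage} $j$ consists of three links:
\begin{enumerate}
\item For each edge $py$ of $H$ with $p\in P$ and $y\in Q$, join $p^{(j-1)}$ to $(p_{-j},y)\in Q_j$.
\item For each edge $yz$ of $H$ with $y\in Q$ and $z\in R$, and each $a\in[q]^{t-1}$, join $(a,y)\in Q_j$ to $(a,z)\in R_j$.
\item For each edge $pz$ of $H$ with $p\in P$ and $z\in R$, join $(p_{-j},z)\in R_j$ to $p^{(j)}$.
\end{enumerate}
\item Call the edge between $(a,y)\in Q_j$ and $(a,z)\in R_j$ a \emph{witness} if $H$ has a triangle $p,y,z$ with $p_{-j}=a$.
\end{enumerate}
\end{mdframed}

Only $q$ vertices $p$ satisfy $p_{-j}=a$, so we can test whether an edge is a witness in $O(q)$ time.

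\begin{lemma}\label{lem:witness}
If $p$ lies in a triangle of $H$, then $\dist(p^{(0)},p^{(t)})=3t$ in $G'(H)$. For every $p\in P$, each path of length less than $5t$ from $p^{(0)}$ to $p^{(t)}$ contains a witness.
\end{lemma}

\begin{proof}
If $p,y,z$ is a triangle, then in stage $j$ we can walk from $p^{(j-1)}$ through $(p_{-j},y)$ and $(p_{-j},z)$ to $p^{(j)}$. This gives a path of length $3t$.

Let $\pi$ be a path of length less than $5t$ from $p^{(0)}$ to $p^{(t)}$. Apply Lemma~\ref{lem:clean} with $\ell=3t$ and with the stages as groups. There is a stage $j$ whose three links are each crossed exactly once. These three crossings are consecutive on $\pi$, so they have the form
\[
b^{(j-1)},\quad (a,y),\quad (a,z),\quad c^{(j)},
\]
where $b,c\in P$ and $b_{-j}=a=c_{-j}$. Before them $\pi$ uses only stages $i<j$, and after them only stages $i>j$. In a stage $i\ne j$, every vertex records the $j$-th digit and every edge preserves it. Hence $b_j=p_j=c_j$, and so $b=c$. The three edges show that $b,y,z$ is a triangle. Therefore the middle edge is a witness.
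\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanner}]
Let $\theta=(1-\mu)/k>0$ and $T=1+\mu+\theta=2\mu+t\theta$. The assumption $\mu\ge1/(k+1)$ gives $\theta\le\mu$ and $t\theta\le1$. Suppose one of the two tasks can be done in $O(n^{T-\delta'})$ time for some $\delta'>0$. We detect triangles in an $N$-vertex graph in truly subcubic time.

By Lemma~\ref{lem:split}, it suffices to solve $O(N^{3-T})$ instances $H$ with $|P|\le N^{t\theta}$ and $|Q|,|R|\le N^\mu$. Let $q=\lceil N^\theta\rceil$, and pad $P$ with isolated vertices to size $q^t$. Each layer of $G'(H)$ has $O(N)$ vertices, because $t\theta\le1$ and $k\theta+\mu=1$. Each link has $O(N^{1+\mu})$ edges, because $t\theta+\mu=1+\theta\le1+\mu$ and $k\theta+2\mu=1+\mu$. After adding isolated vertices, $G'(H)$ has $n=\Theta(N)$ vertices and at most $n^{1+\mu}$ edges. We build it in $O(N^{1+\mu})=O(N^{T-\theta})$ time and compute the spanner or emulator $F$.

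If $p$ lies in a triangle, then Lemma~\ref{lem:witness} gives
\begin{equation}\label{eq:short}
\dist_F(p^{(0)},p^{(t)})\le 3t+2k+1<5t .
\end{equation}

\paragraph{Part (a).}
Accept if $F$ contains a witness. A witness yields a triangle by definition. Conversely, if there is a triangle, then $F$ contains a witness by \eqref{eq:short} and Lemma~\ref{lem:witness}, since $F$ is a subgraph. Testing all edges of $F$ takes $O(qN^{1+\mu-\delta})=O(N^{T-\delta})$ time.

\paragraph{Part (b).}
Run Dijkstra's algorithm in $F$ from each vertex of $P_0$, and accept if \eqref{eq:short} holds for some $p$. If there is a triangle, we accept. If we accept, then $p^{(0)}$ and $p^{(t)}$ are also at distance less than $5t$ in $G'(H)$, so there is a triangle by Lemma~\ref{lem:witness}. Each search visits only the component of its source. The searches take $\tO(q^tN^{2\mu-\delta})=\tO(N^{T-\delta})$ time in total, where we assume without loss of generality that $\delta\le2\mu$.

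\medskip
In both parts, the total time over all instances is $\tO(N^{3-\min\{\delta,\delta',\theta\}})$. By \cite{VW18}, this contradicts the combinatorial BMM hypothesis.
\end{proof}

\end{document}
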